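\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\renewcommand{\k}{\mathfrak{k}}
\renewcommand{\l}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\s}{\subseteq}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sll}{\mathbin{/\mkern-5mu/}}
\newcommand{\slll}{\mathbin{/\mkern-5mu/\mkern-5mu/}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
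\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Lipschitz normal form for singular hyperk\"ahler quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the zero set of a hyperk\"ahler moment map for a compact group is, near any orbit, equivariantly bi-Lipschitz to a quadratic model. On the quotient, this gives charts which preserve two of the K\"ahler forms exactly and the third up to an error $O(r^2)$, uniformly over all strata. Mayrand's stratification theorem follows without its hypothesis that the action complexifies, and the metric tangent cones are linear hyperk\"ahler quotients. We also prove that the normalization of every hyperk\"ahler quotient, and hence of every linear complex-symplectic reduction by a reductive group, has symplectic singularities. Examples show that the exponent $2$ is optimal, that the normal form cannot be made $C^3$, and that the normalization cannot be omitted.
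\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Suppose that a compact Lie group $K$ acts on a hyperk\"ahler manifold $M$ with hyperk\"ahler moment map $\mu$. When the action is not free, the quotient
\[
M\slll K\coloneqq\mu^{-1}(0)/K
\]
of \cite{HKLR} is usually singular. Dancer--Swann \cite{DS}, following Sjamaar--Lerman \cite{SL} and Nakajima \cite{Nak}, cut it into hyperk\"ahler manifolds according to orbit type. Mayrand \cite{May} proved that these pieces form a Whitney stratification of a complex-analytic Poisson space, which is locally isomorphic to a linear complex-symplectic reduction. Related local models appear in \cite{Los,JKK}. Mayrand's theorem assumes that the action extends to a holomorphic action of $K_\C$, and its local model controls only two of the three K\"ahler forms. We go further in three ways.

First, we remove the hypothesis on the action. In particular, every complex structure of $M$ makes the quotient a stratified complex-analytic space. For K\"ahler quotients, a complex structure was obtained without this hypothesis by Heinzner--Huckleberry--Loose \cite{HHL}.

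Second, we give a normal form for the whole zero set $\mu^{-1}(0)$, and it controls the metric. Near any point, the quotient metric agrees with that of a linear quotient up to a factor $1+O(r^2)$, with one constant for all the strata that accumulate at the point. The closest earlier results are those of Namikawa--Odaka \cite[\S6.3]{NO}. Under additional hypotheses, they show that hyperk\"ahler quotients have symplectic singularities and that the Donaldson--Sun theory of metric tangent cones applies to them. They also obtain some rate $O(r^\delta)$ at isolated singularities of smoothable projective symplectic varieties, in the spirit of Hein--Sun \cite{HS}.

Third, we show that the normalization of $M\slll K$ always has symplectic singularities in the sense of Beauville \cite{Bea}. Kaledin, Lehn and Sorger conjectured that, for a representation $U$ of a reductive group, the irreducible components of the reduction of $U\oplus U^*$ are symplectic varieties; see \cite[Conjecture 2.1]{Ter}. This is known for finite groups, for quiver varieties \cite{BS}, and for tori and $3$-large representations \cite{HSS}, among other cases. We prove that it always holds after normalization, and that it fails as stated. (The conjecture has a second half, on symplectic resolutions, which we do not address; see \cite{FL}.)

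The main tool is an estimate for arbitrary representations of compact groups: the orthogonal projection of an equivariant Lipschitz vector field onto the orbits is again Lipschitz, even where the dimension of the orbits jumps.

\subsection{Statements of results}

As in \cite{May}, a \defn{tri-Hamiltonian hyperk\"ahler manifold} $(M,K,\mu)$ consists of a hyperk\"ahler manifold $(M,g,\sI,\sJ,\sK)$, an action of a compact Lie group $K$ preserving this structure, and an equivariant moment map $\mu=(\mu_\sI,\mu_\sJ,\mu_\sK)$. We put $\omega_\C\coloneqq\omega_\sJ+i\omega_\sK$ and $\mu_\C\coloneqq\mu_\sJ+i\mu_\sK$. The \defn{pieces} of $M\slll K$ are the connected components of its subsets of fixed orbit type. Each is a hyperk\"ahler manifold, and we use the same letters for its structure.

Fix $p\in\mu^{-1}(0)$, with image $q\in M\slll K$ and stabilizer $L\coloneqq K_p$. The \defn{slice} at $p$ is the orthogonal complement $V\s T_pM$ of the quaternionic span of $T_p(K\cdot p)$. It is a flat hyperk\"ahler manifold on which $L$ acts linearly, with a quadratic moment map $\phi$. We write $r$ for the function on $V\slll L=\phi^{-1}(0)/L$ induced by the norm of $V$.

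\begin{theorem}\label{thm:normal}
Let $(M,K,\mu)$ be any tri-Hamiltonian hyperk\"ahler manifold and let $p\in\mu^{-1}(0)$. There are an open ball $B\s V$ centred at $0$, a constant $C$, and a $K$-equivariant bi-Lipschitz embedding $\Psi:K\times_LB\to M$ with $\Psi[1,0]=p$, such that the following hold.
\begin{itemize}
\item[\textup{(i)}] $\Psi$ maps $K\times_L(\phi^{-1}(0)\cap B)$ onto an open subset of $\mu^{-1}(0)$. Hence it induces a homeomorphism $\psi$ from $U_0\coloneqq(\phi^{-1}(0)\cap B)/L$ onto an open neighbourhood $U$ of $q$.
\item[\textup{(ii)}] For each piece $S_0$ of $V\slll L$, the map $\psi$ is a diffeomorphism from $S_0\cap U_0$ onto a connected component of $S\cap U$, for some piece $S$ of $M\slll K$. It preserves $\omega_\sJ$, $\omega_\sK$ and $\sI$.
\item[\textup{(iii)}] On every $S_0\cap U_0$, the metric $g_0$ of $V\slll L$ satisfies
\[
(1-Cr^2)\,g_0\le\psi^*g\le(1+Cr^2)\,g_0.
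\]
\end{itemize}
\end{theorem}

Let $\O_\sI$ be the sheaf of functions on $M\slll K$ which descend locally from $K$-invariant $\sI$-holomorphic functions on open subsets of $M$. Let $d$ be the path metric, defined using finite concatenations of curves each of which is smooth in a single piece away from its endpoints. Finally, let $H\coloneqq L_\C$ and $\Phi\coloneqq\phi_\sJ+i\phi_\sK$. All varieties and complex-analytic spaces are taken with their reduced structure.

\begin{theorem}\label{thm:structure}
Let $(M,K,\mu)$ be any tri-Hamiltonian hyperk\"ahler manifold.
\begin{itemize}
\item[\textup{(i)}] \textbf{\emph{Stratification.}} $(M\slll K,\O_\sI)$ is a complex-analytic space. The pieces, with their complex structures $\sI$, form a complex-analytic Whitney stratification, and hence a topological stratification.
\item[\textup{(ii)}] \textbf{\emph{Holomorphic Poisson structure.}} $\O_\sI$ has a unique Poisson bracket which restricts on every piece to the bracket of $\omega_\C$.
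\item[\textup{(iii)}] \textbf{\emph{Real Poisson structure.}} The real functions which are locally smooth functions of finitely many sections of $\O_\sK$ form a Poisson algebra for the forms $\omega_\sI$ of the pieces. This algebra separates points and determines these forms.
\item[\textup{(iv)}] \textbf{\emph{Local model.}} The map $\psi$ is a stratified Poisson biholomorphism from a neighbourhood of $0$ in $\Phi^{-1}(0)\sll H$ onto $U$.
\item[\textup{(v)}] \textbf{\emph{Tangent cones.}} The metric $d$ induces the quotient topology, and for small $\rho$ the map $\psi$ is $(1+C\rho^2)$-bi-Lipschitz on $\{r<\rho\}$. In particular, the Gromov--Hausdorff tangent cone at $q$ is unique and equal to $V\slll L$.
\end{itemize}
\end{theorem}

A normal complex space has \defn{symplectic singularities} if its regular locus carries a holomorphic symplectic form which extends holomorphically to a resolution. Such singularities are canonical, Gorenstein and rational \cite{Bea}.

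\begin{theorem}\label{thm:sing}
The closure of every piece of $M\slll K$ is an analytic subset, and its normalization has symplectic singularities with respect to $\omega_\C$. In particular, the normalization of $(M\slll K,\O_\sI)$ has symplectic singularities.
\end{theorem}

\begin{corollary}\label{cor:KLS}
For every symplectic representation $V$ of a complex reductive group $H$, with quadratic moment map $\Phi$, the normalization of each irreducible component of $\Phi^{-1}(0)\sll H$ is a symplectic variety.
\end{corollary}

The zero set of a single moment map is a quadratic cone in suitable smooth coordinates \cite{AMM}. One might hope for the same here, and one might hope to dispense with the normalization. Neither is possible.

\begin{theorem}\label{thm:sharp}\
\begin{itemize}
\item[\textup{(i)}] In Theorem~\textup{\ref{thm:normal}(iii)}, $Cr^2$ cannot be replaced by $o(r^2)$.
\item[\textup{(ii)}] There is a tri-Hamiltonian torus action on $M=T^*\Gr(2,6)$, with a fixed point $p\in\mu^{-1}(0)$, such that no local $C^3$ diffeomorphism $(V,0)\to(M,p)$ maps $\phi^{-1}(0)$ into $\mu^{-1}(0)$.
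\item[\textup{(iii)}] For $H=\Sp_4(\C)$ and $U=\C^5\oplus\C^4\oplus\C^4$, the reduction of $U\oplus U^*$ has an irreducible component which is not normal.
\end{itemize}
\end{theorem}

We do not know whether $\Psi$ can be taken to be $C^1$ or $C^2$.

\begin{remark}
If the action complexifies, the holomorphic slice theorem \cite{Sja} identifies $\O_\sI$ with the sheaf of \cite{May}. The algebra in Theorem~\ref{thm:structure}(iii) differs from the one used there, for the reason given in Remark~\ref{rem:bracket}.
\end{remark}

\begin{remark}
For symplectic representations which are not of the form $U\oplus U^*$, non-normal reductions were already known: some nilpotent orbit closures are examples \cite{KP}.
\end{remark}

\subsection{Organization of the paper}

We collect the results we cite in \S\ref{sec:prelim} and prove the Lipschitz estimate in \S\ref{sec:lip}. Theorem~\ref{thm:normal} is proved in \S\ref{sec:normal}, Theorems~\ref{thm:structure} and~\ref{thm:sing} in \S\ref{sec:structure}, and Theorem~\ref{thm:sharp} in \S\ref{sec:sharp}.

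\section{Preliminaries}\label{sec:prelim}

Our conventions are $\omega_\sI(u,v)=g(\sI u,v)$ and $d\mu_\sI^\xi=\omega_\sI(\xi^\#,\cdot)$, where $\mu_\sI^\xi=\ip{\mu_\sI,\xi}$ and $\xi^\#$ is the vector field generated by $\xi\in\k$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{The pieces}\label{sub:pieces}

Let $\pi:\mu^{-1}(0)\to M\slll K$ be the quotient map and let $S$ be a piece. By \cite{DS} (see also \cite[Theorem 1.1]{May}), $\pi^{-1}(S)$ is a submanifold of $M$, and $S$ has a unique hyperk\"ahler structure for which $\pi^{-1}(S)\to S$ is a submersion pulling the K\"ahler forms back to those of $M$. This submersion is Riemannian. No complexified action is needed for these facts.

\subsection{Linear quotients}\label{sub:linear}

Let a compact group $L$ act linearly on a quaternionic Hermitian vector space $V$, and define $H$, $\phi$ and $\Phi$ as in the introduction. We use three known results.

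\begin{itemize}
\item[(L1)] If $x\in\phi^{-1}(0)$, then $H\cdot x$ is closed and $H_x=(L_x)_\C$. The inclusion $\phi^{-1}(0)\s\Phi^{-1}(0)$ induces a homeomorphism from $V\slll L$ onto the subvariety $\Phi^{-1}(0)\sll H$ of $V\sll H=\Spec\C[V]^H$. See \cite{KN,Sja}.
\item[(L2)] If $H\cdot y$ is closed, pullback identifies the holomorphic germs on $V\sll H$ at $[y]$ with the holomorphic germs on $V$ at $y$ which are $H_y$-invariant and annihilated by $\h$. This is a consequence of Luna's slice theorem \cite{Lun,Sno}.
\item[(L3)] The pieces of $V\slll L$ are the connected components of the intersections of $\Phi^{-1}(0)\sll H$ with the Luna strata of $V\sll H$, so they are finitely many locally closed subvarieties. They are nonsingular, with complex structure $\sI$, and form a Whitney stratification. The Poisson bracket of invariant functions induces a bracket on the holomorphic functions of the quotient, which restricts on each piece to that of $\omega_\C$. This is the linear case of \cite[Theorem 1.4(i),(ii) and \S4]{May}.
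\end{itemize}

Each piece $S_0$ is invariant under positive dilations and under translations by $V^L$, and $V^L$ is the piece through $0$. It follows that $S_0\cap\{r<\rho\}$ is connected, and that its closure contains $V^L\cap\{r<\rho\}$.

\subsection{Extension of differential forms}

We need the following case of a theorem of Kebekus--Schnell.

\begin{theorem}[{\cite[Theorem 1.4]{KS}}]\label{thm:KS}
Let $Z$ be an irreducible reduced complex space and $\tilde Z\to Z$ a resolution. Suppose that, over every open subset of $Z$, all holomorphic forms of top degree on the regular locus extend to $\tilde Z$. Then the same holds for holomorphic forms of every degree.
\end{theorem}

\section{A Lipschitz version of Moser's argument}\label{sec:lip}

\subsection{Overview}

We will deform a real moment map to its quadratic part while moving points only along complexified orbits, so that the complex equation $\Phi=0$ is preserved. This requires inverting the Gram matrix of the generating vector fields, which degenerates near singular orbits. Theorem~\ref{thm:proj} shows that the degeneration is harmless. For tori, its first assertion is a form of the boundedness of weighted projections proved by Stewart \cite{Ste} and Todd \cite{Tod}.

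\subsection{Projection onto the orbits}

Let a compact Lie group $L$ of dimension $n$ act orthogonally on a Euclidean space $E$, and fix an invariant inner product on $\l$. For $x\in E$, let $\lambda_1(x)\le\dots\le\lambda_n(x)$ be the singular values of the map $\l\to E$, $\xi\mapsto\xi x$. For $1\le k\le n$, the set
\[
E_k\coloneqq\{y\in E:\dim\l_y\ge k\}
\]
is a closed invariant cone containing $0$. Constants in this subsection depend only on the representation.

\begin{lemma}\label{lem:dist}
We have $\dist(x,E_k)\le C\lambda_k(x)$ for all $x\in E$.
\end{lemma}

\begin{proof}
We use induction on $n$. Both sides are $L$-invariant, homogeneous of degree one, and unchanged by adding to $x$ a vector annihilated by $\l$. So we may assume that no nonzero vector is annihilated by $\l$, and by compactness it suffices to prove the inequality near a given unit vector $x_0$. Its stabilizer $L'$ has dimension $n'<n$. If $k>n'$, then $\lambda_k(x_0)>0$ and the inequality is clear.

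Let $k\le n'$. Up to the action of $L$, a point near $x_0$ has the form $x=x_0+w$, with $w$ small in the $L'$-module $E'\coloneqq(\l x_0)^\perp$. For $\xi=\xi'+\xi''$ with $\xi'\in\l'$ and $\xi''\perp\l'$, we have
\[
\xi x=\xi'w+\xi''x_0+\xi''w,
\]
and the first two terms are orthogonal. Hence $|\xi x|^2\ge c(|\xi'w|^2+|\xi''|^2)$ for small $w$. The singular values $\lambda'_j(w)$ for the action of $L'$ on $E'$ are at most $1$ when $w$ is small, so the min-max principle gives $\lambda_k(x)\ge c\lambda'_k(w)$. By induction, there is $w'\in E'$ with $\dim\l'_{w'}\ge k$ and $|w-w'|\le C\lambda'_k(w)$. The point $x_0+w'$ lies in $E_k$.
\end{proof}

Let $D\s E$ be a closed ball centred at $0$. For a map $Y:D\to E$, let $PY(x)$ be the orthogonal projection of $Y(x)$ onto $\l x$. There is a unique $\eta(x)\in\l_x^\perp$ with $PY(x)=\eta(x)x$. If $Y$ is equivariant, so is $PY$.

\begin{theorem}\label{thm:proj}
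If $Y:D\to E$ is equivariant and $\Lambda$-Lipschitz, then $|\eta(x)|\le C\Lambda$ for all $x\in D$, and $PY$ is $C\Lambda$-Lipschitz. The constant $C$ does not depend on $D$ or $Y$.
\end{theorem}

\begin{proof}
We may take $\Lambda=1$. Put $R\coloneqq Y-PY$. By equivariance, $\l_y$ annihilates $Y(y)$ and $R(y)$ for every $y\in D$.

\emph{Step 1: an adapted basis.} Fix $x\in D$, and put $s\coloneqq\dim\l_x$ and $\lambda_k\coloneqq\lambda_k(x)$. For $s<k\le n$, let $y_k$ be a point of $E_k$ nearest to $x$ and let $w_k\coloneqq x-y_k$. Since $E_k$ is an invariant cone, $w_k$ is orthogonal to $y_k$ and to $\l y_k$. In particular $y_k\in D$. By Lemma~\ref{lem:dist}, $|w_k|\le C\lambda_k$. As $\dim\l_{y_k}\ge k$, we can choose successively an orthonormal basis $\xi_{s+1},\dots,\xi_n$ of $\l_x^\perp$ with $\xi_k\in\l_{y_k}$.

We have $\xi_kx=\xi_kw_k$, and for all $\zeta\in\l$,
\[
\ip{\xi_kw_k,\zeta y_k}=-\ip{w_k,[\xi_k,\zeta]y_k}=0,\qquad
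\ip{\xi_kw_k,Y(y_k)}=-\ip{w_k,\xi_kY(y_k)}=0.
\]
Therefore
\begin{equation}\label{eq:rows}
\begin{aligned}
|\ip{\xi_kx,\zeta x}|&=|\ip{\xi_kw_k,\zeta w_k}|\le C\lambda_k^2|\zeta|,\\
|\ip{\xi_kx,Y(x)}|&=|\ip{\xi_kw_k,Y(x)-Y(y_k)}|\le C\lambda_k^2.
\end{aligned}
\end{equation}
Let $\Gamma\coloneqq(\ip{\xi_jx,\xi_kx})_{j,k>s}$ and $\Delta\coloneqq\diag(\lambda_{s+1},\dots,\lambda_n)$, so that $\det\Gamma=\det\Delta^2$. By \eqref{eq:rows} and the symmetry of $\Gamma$, the matrices $\Delta^{-2}\Gamma$ and $\Delta^{-1}\Gamma\Delta^{-1}$ have bounded entries. Both have determinant $1$, so their inverses are bounded too.

The coordinates of $\eta(x)$ solve $\Gamma\eta=b$, where $b_k=\ip{\xi_kx,Y(x)}$. Since $\Delta^{-2}b$ is bounded by \eqref{eq:rows}, we get $|\eta(x)|\le C$. The bound on the second inverse gives
\begin{equation}\label{eq:lower}
\sum_{k>s}\lambda_k|\ip{\zeta,\xi_k}|\le C|\zeta x|\qquad(\zeta\in\l).
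\end{equation}

\emph{Step 2: a two-point inequality.} Suppose that $y\in D$ satisfies
\begin{equation}\label{eq:good}
|\zeta R(y)|\le N|\zeta y|\qquad\text{for all }\zeta\in\l.
\end{equation}
We claim that
\begin{equation}\label{eq:twopoint}
|PY(x)-PY(y)|\le C(1+N)|x-y|\qquad\text{for all }x\in D.
\end{equation}
Put $u\coloneqq x-y$ and $\zeta\coloneqq\eta(x)-\eta(y)$. Then $|\zeta|\le C$, and
\[
\zeta x=\bigl(Y(x)-Y(y)-\eta(y)u\bigr)+R(y)-R(x).
\]
Now $\ip{\zeta x,R(x)}=0$ and $\ip{\zeta x,R(y)}=\ip{\zeta u,R(y)}=-\ip{u,\zeta R(y)}$. Hence
\[
|\zeta x|^2\le C|u||\zeta x|+N|u||\zeta y|\le(C+N)|u||\zeta x|+CN|u|^2.
\]
Thus $|\zeta x|\le C(1+N)|u|$. Since $PY(x)-PY(y)=\zeta x+\eta(y)u$, the claim follows.

\emph{Step 3: induction.} We show by descending induction on $s$ that \eqref{eq:good} holds, with a constant $N_s$, at all points whose stabilizer has dimension at least $s$. We can take $N_n=0$. Let $\dim\l_x=s<n$. The points $y_k$ of Step 1 have stabilizers of larger dimension, so \eqref{eq:twopoint} applies to them. As $\xi_kR(y_k)=0$,
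\[
|\xi_kR(x)|\le C|R(x)-R(y_k)|\le C(1+N_{s+1})\lambda_k.
\]
Since $\l_x$ annihilates $R(x)$, this and \eqref{eq:lower} give $|\zeta R(x)|\le C(1+N_{s+1})|\zeta x|$ for all $\zeta$. This completes the induction, and \eqref{eq:twopoint} now holds for all $x$ and $y$ with $N=N_0$.
\end{proof}

\subsection{Straightening a moment map}

Let $L$ act unitarily on a Hermitian vector space $(V,\sI)$, with K\"ahler form $\omega_0$ and quadratic moment map $\nu_0$, and let $H=L_\C$. Write $B_\rho$ for the open ball of radius $\rho$ about $0$.

\begin{proposition}\label{prop:moser}
Let $\omega_1$ be a smooth, closed, invariant $2$-form near $0$ with $\omega_1-\omega_0=O(|x|^2)$, and let $\nu_1$ be its moment map vanishing at $0$. On a small ball $B$, there are equivariant bi-Lipschitz open embeddings $F_t:B\to V$, for $t\in[0,1]$, which fix $0$ and have the following properties.
\begin{itemize}
\item[\textup{(i)}] $F_0=\mathrm{id}$ and $\nu_1\circ F_1=\nu_0$.
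\item[\textup{(ii)}] $F_t-\mathrm{id}$ is $C\rho^2$-Lipschitz on each $B_\rho\s B$.
\item[\textup{(iii)}] $F_t(x)$ is smooth in $(t,x)$ when $x$ ranges over a fixed orbit type.
\item[\textup{(iv)}] $F_t(x)\in H\cdot x$ and $\partial_tF_t(x)\in\h F_t(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
The radial homotopy formula gives a smooth invariant $1$-form $\alpha=O(|x|^3)$ with $d\alpha=\omega_1-\omega_0$. Then $\nu_1^\xi-\nu_0^\xi=-\alpha(\xi x)$, because both sides have the same differential and vanish at $0$. Let $\omega_t\coloneqq\omega_0+t\,d\alpha$ and $\nu_t\coloneqq\nu_0+t(\nu_1-\nu_0)$. Define a field of endomorphisms $A$ and a vector field $a$, both smooth and equivariant, by
\[
\ip{u,A_xv}=(d\alpha)_x(u,\sI v),\qquad\ip{u,a(x)}=\alpha_x(u).
\]

Consider the Banach space of equivariant Lipschitz maps $\overline B_\rho\to V$ vanishing at $0$, normed by the Lipschitz constant. On this space, $P$ has norm at most $C$ by Theorem~\ref{thm:proj}. Multiplication by $A$ has norm at most $C\rho^2$, and $\|a\|\le C\rho^2$. For small $\rho$, the series
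\[
Y_t\coloneqq\sum_{j\ge0}(-tPA)^jPa
\]
therefore converges, with $\|Y_t\|\le C\rho^2$. The value $Y_t(x)$ does not depend on $\rho$, since $P$ and $A$ act pointwise. From $Y_t=P(a-tAY_t)$ we get
\begin{equation}\label{eq:moser}
Y_t(x)\in\l x,\qquad\omega_t(\xi x,\sI Y_t(x))=\alpha_x(\xi x)\quad(\xi\in\l).
\end{equation}

Let $F_t$ be the flow of the time-dependent Lipschitz vector field $\sI Y_t$. On a small ball it exists for $t\in[0,1]$, consists of equivariant bi-Lipschitz open embeddings, and satisfies $|F_t(x)|\le2|x|$. Gr\"onwall's inequality gives (ii). By \eqref{eq:moser}, $\partial_t\nu_t+d\nu_t(\sI Y_t)=0$, which gives (i).

Being equivariant and injective, $F_t$ preserves stabilizers. Over the submanifold of points of a fixed orbit type, the spaces $\l x$ form a smooth vector bundle, and \eqref{eq:moser} is a smooth nondegenerate linear system for $Y_t$. So $\sI Y_t$ is smooth there. It is tangent to this submanifold because its value at $x$ is fixed by $L_x$. This proves (iii). Along a trajectory we can thus write $\partial_tF_t(x)=i\eta_tF_t(x)$ with $\eta_t\in\l$ smooth in $t$. Then $F_t(x)=h_tx$, where $h_t\in H$ solves $\dot h_t=i\eta_th_t$ with $h_0=1$. This proves (iv).
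\end{proof}

\section{The local normal form}\label{sec:normal}

\subsection{Overview}

We now prove Theorem~\ref{thm:normal}. The equations $\mu=0$ have components along the orbit, which we solve by the implicit function theorem, and components along the stabilizer. Of the latter, the complex ones become quadratic in Darboux coordinates, and the real ones are handled by Proposition~\ref{prop:moser}. All neighbourhoods below are invariant and are shrunk as needed.

\subsection{A holomorphic slice}

Choose an $L$-invariant splitting $\k=\l\oplus\m$, and let $T\coloneqq T_p(K\cdot p)\cong\m$. Since $\mu(p)=0$, the space $T$ is isotropic for all three K\"ahler forms. So we have an orthogonal decomposition
\[
T_pM=T\oplus\sI T\oplus W,\qquad W\coloneqq\sJ T\oplus\sK T\oplus V.
\]

Take $\sI$-holomorphic coordinates with values in $T_pM$, tangent to the identity at $p$, whose Christoffel symbols vanish at $p$. Averaging over $L$ preserves these conditions, so we may assume that the coordinates are equivariant. We use them to identify a neighbourhood of $p$ with a neighbourhood of $0\in T_pM$. The three K\"ahler forms are parallel, so they are constant up to $O(|z|^2)$. As $V$ and $V^\perp$ are orthogonal for each of them, we obtain the following.

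\begin{lemma}\label{lem:second}
Let $f$ be a smooth map from a neighbourhood of $0\in V$ to $M$, with $f(v)=v+f_2(v)+O(|v|^3)$, where $f_2$ is quadratic with values in $V^\perp$. Then each K\"ahler form of $M$ pulls back to the corresponding form of $V$, up to $O(|v|^2)$.\qed
\end{lemma}

The Lie algebra $\g\coloneqq\k\otimes\C$ acts by holomorphic vector fields, with $(i\xi)^\#=\sI\xi^\#$. This generates a local holomorphic action near $p$, which is all that we need. We write $e^\zeta z$ for the time-one flow of $\zeta^\#$, for small $\zeta\in\g$. It preserves $\omega_\C$ and $\mu_\C^{-1}(0)$. The map
\[
\m_\C\times W\to M,\qquad(\zeta,w)\mapsto e^\zeta w
\]
is an $L$-equivariant local biholomorphism at $0$. Let $\pr$ be the $W$-component of its inverse.

\begin{lemma}\label{lem:pr}
For $z$ near $p$, the space $\g^\#_z$ is the preimage of $\h^\#_{\pr(z)}$ under $d\pr_z$.
\end{lemma}

\begin{proof}
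Write $z=e^\zeta w$. The fibre $e^{\m_\C}w$ of $\pr$ is tangent to $\g^\#$, and $\pr\circ e^\zeta$ is the identity on $W$. The differential of $e^\zeta$ maps $\g_w^\#$ onto $\g_z^\#$, and $\h_w^\#\s W$. So $\g_z^\#$ contains the preimage in question. Both spaces have dimension $\dim\m_\C+\dim\h_w^\#$.
\end{proof}

The differential of $\mu_\C|_\m$ at $p$ vanishes on $V$ and is an isomorphism on $\sJ T\oplus\sK T$. Hence
\[
N\coloneqq\{w\in W:\mu_\C(w)|_\m=0\}
\]
is the graph of an equivariant holomorphic map $V\to\sJ T\oplus\sK T$ vanishing to second order. By Lemma~\ref{lem:second}, the form $\omega_\C|_N$, regarded as a form on $V$, is constant up to $O(|v|^2)$. The difference has an invariant holomorphic primitive which is $O(|v|^3)$. Moser's proof of the Darboux theorem therefore makes the form constant by an equivariant biholomorphism $v\mapsto v+O(|v|^3)$.

We obtain an equivariant holomorphic parametrization $\iota$ of $N$ by a ball in $V$. It has the form required in Lemma~\ref{lem:second}, it extends to a local biholomorphism $\iota\oplus\mathrm{id}$ of $W=V\oplus(\sJ T\oplus\sK T)$, and
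\begin{equation}\label{eq:iota}
\iota^*\omega_\C=\omega_\C|_V,\qquad(\mu_\C\circ\iota)|_\l=\Phi.
\end{equation}
The second equality holds because both sides are moment maps vanishing at $0$.

\subsection{The real equations along the orbit}

Consider the equation
\[
\mu_\sI(e^{im}\iota(v))|_\m=0
\]
for $(m,v)\in\m\times V$. At the origin, its derivative in $v$ vanishes, and its derivative in $m$ is the nondegenerate form $g_p(\xi^\#,m^\#)$ on $\m$. So it has a unique small solution $m(v)$, which is smooth, equivariant and $O(|v|^2)$. Put
\[
\sigma(v)\coloneqq e^{im(v)}\iota(v)=\iota(v)+\sI m(v)^\#_p+O(|v|^3).
\]
By Lemma~\ref{lem:second}, $\omega_1\coloneqq\sigma^*\omega_\sI$ differs by $O(|v|^2)$ from $\omega_0\coloneqq\omega_\sI|_V$. Its moment map is $\nu_1\coloneqq(\mu_\sI\circ\sigma)|_\l$.

The map $(m,w)\mapsto e^{im}w$ parametrizes an $L$-invariant submanifold whose tangent space at $p$ is complementary to $T$. By the slice theorem, $[k,m,w]\mapsto ke^{im}w$ is a diffeomorphism from a neighbourhood of the zero section of $K\times_L(\m\times W)$ onto a neighbourhood of $K\cdot p$. Moreover, $\mu(ke^{im}w)=0$ if and only if $\mu_\C(w)=0$ and $\mu_\sI(e^{im}w)=0$. These conditions say that $w=\iota(v)$ and $m=m(v)$ for some $v$ with $\Phi(v)=0$ and $\nu_1(v)=0$. This proves:

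\begin{lemma}\label{lem:level}
For a small ball $B'\s V$, the map $[k,v]\mapsto k\sigma(v)$ is a smooth equivariant embedding of $K\times_LB'$ in $M$. It maps $K\times_L\{v\in B':\Phi(v)=0,\ \nu_1(v)=0\}$ onto an open subset of $\mu^{-1}(0)$.\qed
\end{lemma}

\subsection{Proof of Theorem \ref{thm:normal}}

Apply Proposition~\ref{prop:moser} to $\omega_1$, with $\nu_0=\phi_\sI$, and put
\[
F\coloneqq F_1,\qquad\Psi[k,x]\coloneqq k\sigma(F(x)).
\]
Since $F(x)\in H\cdot x$, we have $\Phi(F(x))=0$ if and only if $\Phi(x)=0$. Also $\nu_1(F(x))=\phi_\sI(x)$. So part (i) follows from Lemma~\ref{lem:level}.

The stabilizer of $\Psi[1,x]$ is $L_x$. If $x'$ is near $x$, then $L_{x'}$ is conjugate in $L$ to a subgroup of $L_x$. If $L_{x'}$ is also conjugate to $L_x$ in $K$, this subgroup is all of $L_x$. Thus each $L$-orbit type is open, and hence also closed, in the corresponding $K$-orbit type. It follows that the connected sets $\psi(S_0\cap U_0)$ are exactly the components of the sets $S\cap U$.

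Let $Q\s B$ be the preimage of $S_0\cap U_0$. By Proposition~\ref{prop:moser}(iii), the map $\sigma\circ F$ is smooth on $Q$, so $\psi$ is smooth on $S_0\cap U_0$. Join $\iota|_Q$ to $\sigma\circ F|_Q$ by the two smooth homotopies
\[
f_t(x)=\iota(F_t(x)),\qquad f_t(x)=e^{it\,m(F(x))}\iota(F(x)).
\]
In both, $f_t$ takes values in $\mu_\C^{-1}(0)$, and $\partial_tf_t(x)$ is the value of $\zeta^\#$ for some $\zeta\in\g$ depending on $(t,x)$. For $u\in T_xQ$ we get
\[
\omega_\C(\partial_tf_t(x),df_t(u))=d(\mu_\C^\zeta\circ f_t)(u)=0.
\]
By Cartan's formula, $f_t^*\omega_\C$ is independent of $t$. With \eqref{eq:iota}, this shows that $\psi$ preserves $\omega_\C$ on each piece. It is therefore an immersion there, and so a diffeomorphism onto its open image. The forms $\omega_\sJ$ and $\omega_\sK$ determine $\sI$, which proves (ii).

Finally, on $T_xQ$ we have $|dF-\mathrm{id}|\le C|x|^2$ by Proposition~\ref{prop:moser}(ii), with $C$ independent of $Q$. Hence
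\[
(\sigma\circ F)^*\omega_\sI-\omega_0=F^*(\omega_1-\omega_0)+(F^*\omega_0-\omega_0)
\]
has norm at most $C|x|^2$ on $T_xQ$. Evaluating on horizontal lifts for the Riemannian submersion $Q\to S_0$ gives $|\psi^*\omega_\sI-\omega_\sI|_{g_0}\le Cr^2$. Since $g=\omega_\sI(\cdot,\sI\,\cdot)$ and $\psi$ preserves $\sI$, part (iii) follows.\qed

\section{The structure of the quotient}\label{sec:structure}

In this section we write $X\coloneqq M\slll K$ and $X_0\coloneqq V\slll L$, and we keep the notation of \S\ref{sec:normal}.

\subsection{Complex-analytic structure}

For $z\in M$, let $\A_z(M)$ be the ring of holomorphic germs at $z$ which are $K_z$-invariant and annihilated by $\k$. By the slice theorem, these are the germs of $K$-invariant holomorphic functions defined near $K\cdot z$. So, for $z\in\mu^{-1}(0)$, the stalk of $\O_\sI$ at $[z]$ consists of the functions induced by $\A_z(M)$. Define $\A_w(W)$ and $\A_y(V)$ in the same way, using $L$.

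\begin{proposition}\label{prop:holo}
The map $\psi$ identifies $\O_\sI|_U$ with the sheaf of holomorphic functions on the open subset $U_0$ of $\Phi^{-1}(0)\sll H$.
\end{proposition}

\begin{proof}
Let $x\in\phi^{-1}(0)\cap B$, $y\coloneqq F(x)$, $w\coloneqq\iota(y)$ and $z\coloneqq\sigma(y)$. All four points have stabilizer $L_x$. A holomorphic germ annihilated by $\k$ is annihilated by $\g$, so Lemma~\ref{lem:pr} gives $\A_z(M)=\pr^*\A_w(W)$. The map $\iota$ has an equivariant holomorphic left inverse, so $\iota^*\A_w(W)=\A_y(V)$. As $\pr\circ\sigma=\iota$, we conclude that
\[
\sigma^*\A_z(M)=\A_y(V).
\]

The point $y$ lies on the closed orbit $H\cdot x$. Its stabilizer $H_y$ is conjugate to $H_x=(L_x)_\C$ and contains it, so $H_y=(L_y)_\C$. By (L2), $\A_y(V)$ is the ring of holomorphic germs on $V\sll H$ at $[x]$. Since $F$ preserves $H$-orbits, it induces the identity on $V\sll H$. Thus the pullback by $\psi$ of the stalk of $\O_\sI$ at $[z]$ consists of the restrictions of these germs to $X_0$.
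\end{proof}

\subsection{Stratification and holomorphic Poisson structure}

By Proposition~\ref{prop:holo}, $(X,\O_\sI)$ is a complex-analytic space. By Theorem~\ref{thm:normal}(ii) and (L3), the pieces are locally closed complex submanifolds, form a locally finite family, and satisfy Whitney's conditions, since all these properties are local.

For the frontier condition, let $S$ and $S'$ be pieces and $q\in S\cap\overline{S'}$. Then $S'$ contains $\psi(S'_0\cap U_0)$ for some piece $S'_0$ of $X_0$. By \S\ref{sub:linear}, $\overline{S'}$ contains $\psi(V^L\cap U_0)$, which is a neighbourhood of $q$ in $S$. So $S\cap\overline{S'}$ is open and closed in $S$, and equals $S$. Whitney stratifications are topological stratifications \cite[Part I, \S1.4]{GM}, so Theorem~\ref{thm:structure}(i) is proved.

A bracket as in Theorem~\ref{thm:structure}(ii) must be given on each piece by $\omega_\C$. Since $\psi$ preserves $\omega_\C$, the function so defined is holomorphic by (L3). This proves parts (ii) and (iv).

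\subsection{Real Poisson structure}

Apply the preceding results to the frame $(\sK,\sI,\sJ)$. They show that $\O_\sK$ is closed under the bracket $\{\cdot,\cdot\}'$ of the $\sK$-holomorphic symplectic form $\omega_\sI+i\omega_\sJ$. On each piece, the bracket of its real part $\omega_\sI$ satisfies
\[
\{f,f'\}=2\{f,f'\}',\qquad\{f,\overline{f'}\}=0\qquad(f,f'\in\O_\sK).
\]
By the chain rule, the algebra in Theorem~\ref{thm:structure}(iii) is closed under this bracket. Local embeddings of $(X,\O_\sK)$ in affine spaces, together with cut-off functions, show that the algebra separates points and that its differentials span the cotangent spaces of the pieces. This proves part (iii).

\begin{remark}\label{rem:bracket}
The algebra used in \cite[\S4.10 of the arXiv version]{May} consists of the restrictions of invariant smooth functions on $M$. It is not closed under the bracket in general. Let $U(1)$ act on $\C^3\times\C^3$ by $(tz,t^{-1}w)$, so that $\mu^{-1}(0)=\{|z|=|w|,\ \sum z_jw_j=0\}$, and let $f=z_1w_1$. On the open piece, $\{\operatorname{Re}f,\operatorname{Im}f\}$ is a nonzero constant multiple of
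\[
|df|^2-\frac{|\ip{df,d\mu_\C}|^2}{|d\mu_\C|^2}=a-\frac{a^2}{|z|^2+|w|^2},\qquad a\coloneqq|z_1|^2+|w_1|^2.
\]
On the real plane $z=(s,t,0)$, $w=(0,0,s+it)$, which lies in $\mu^{-1}(0)$, this equals $s^2-s^4/(2s^2+2t^2)$, which is not smooth. We make no use of that part of \cite{May}.
\end{remark}

\subsection{Tangent cones}

On the pieces of $X_0$ we have $|dr|\le1$, and the ray from the vertex to a point has length $r$. By Theorem~\ref{thm:normal}(iii), $\psi$ changes the lengths of curves in $\{r<4\rho\}$ by a factor $1+O(\rho^2)$. In either space, two points of $\{r<\rho\}$ are joined through the vertex by a path of length at most $2\rho(1+O(\rho^2))$. A path between them which leaves $\{r<4\rho\}$ has length at least $6\rho(1-O(\rho^2))$. So, for small $\rho$, both distances are computed inside $\{r<4\rho\}$, and $\psi$ is $(1+C\rho^2)$-bi-Lipschitz on $\{r<\rho\}$.

The same estimates show that the sets $\psi(\{r<\rho\})$ and the $d$-balls about $q$ are nested in one another, with ratio of radii tending to $1$. Hence $d$ induces the topology of $X$. Dilations rescale the metric of $X_0$, so $(X,\lambda d,q)$ converges to $(X_0,d,0)$ as $\lambda\to\infty$. This completes the proof of Theorem~\ref{thm:structure}.\qed

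\subsection{Symplectic singularities}

The argument uses only the holomorphic part of the local model. Its mechanism, that a volume form of positive weight is integrable at the vertex of a cone, is familiar from the theory of quasi-homogeneous singularities \cite{Fle}. We give a piece of complex dimension $2n$ the measure $\omega_\C^n\wedge\overline{\omega}_\C^{\,n}$.

\begin{lemma}\label{lem:volume}
Every point of $X$ has a neighbourhood which meets each piece in a set of finite volume.
\end{lemma}

\begin{proof}
The map $\psi$ preserves volume, and $X_0$ has finitely many pieces. So it suffices to show that $S_0\cap\{r\le1\}$ has finite volume for every piece $S_0$ of a linear quotient $V\slll L$. We use induction on the dimension and the number of components of $L$.

The subspace $V^L$ splits off as a flat factor, so we may assume that $V^L=0$. The only piece of dimension zero is then the vertex, so let $\dim_\C S_0=2n>0$. Every point of the compact set $\{\frac12\le r\le1\}$ has as stabilizer a proper subgroup of $L$. Applying Theorem~\ref{thm:normal} to $M=V$ at these points, and then the induction hypothesis, we find that $S_0\cap\{\frac12\le r\le1\}$ has finite volume $v$. Dilation by $t$ multiplies $\omega_\C$ by $t^2$. The total volume is therefore at most $v\sum_{j\ge0}2^{-4nj}<\infty$.
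\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Let $S$ be a piece of complex dimension $2n$. By the local model and (L3), $\overline S$ is an irreducible analytic set, and $\overline S\setminus S$ is an analytic subset which is a union of pieces of smaller dimension. All pieces have even complex dimension, so this subset has codimension at least two.

Let $Z$ be the normalization of $\overline S$. It contains $S$ as an open set whose complement has codimension at least two. Hence $\omega_\C$ extends to a closed holomorphic form on $Z_{\mathrm{reg}}$. The extension is nondegenerate, since the zero set of $\omega_\C^n$ would be a divisor disjoint from $S$.

Let $\tilde Z\to Z$ be a resolution. The pullback of $\omega_\C^n$ is a holomorphic form of top degree outside a proper analytic subset of $\tilde Z$. By Lemma~\ref{lem:volume}, it is locally square-integrable on $\tilde Z$, so it extends holomorphically. Since $Z$ is normal, every local top-degree form on $Z_{\mathrm{reg}}$ is $f\omega_\C^n$ with $f$ holomorphic on an open subset of $Z$, so it extends as well. By Theorem~\ref{thm:KS}, $\omega_\C$ extends to $\tilde Z$.

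The irreducible components of $X$ are closures of pieces, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KLS}]
A maximal compact subgroup $L$ of $H$ maps into a maximal compact subgroup of $\Sp(V)$. So it preserves a quaternionic Hermitian structure whose form $\omega_\C$ is the given symplectic form. Apply Theorem~\ref{thm:sing} to $V\slll L$. The form on each piece is algebraic, being the inverse of an algebraic Poisson structure. Its holomorphic extension to an algebraic resolution is therefore regular.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We prove the three parts of Theorem~\ref{thm:sharp} in turn.

\subsection{The exponent}

If $K$ is trivial, $\psi$ is a smooth chart. An estimate $\psi^*g=g_0+o(r^2)$ would then force the curvature to vanish at $p$. Any non-flat hyperk\"ahler manifold thus proves part (i).

\subsection{A zero set which is not quadratic}

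For complex matrices $a$ of size $6\times2$ and $b$ of size $2\times6$, and an indeterminate $\tau$, put
\[
\mathbf a\coloneqq a-\tau b^*,\qquad\mathbf b\coloneqq b+\tau a^*.
\]
Up to constant factors, the hyperk\"ahler moment maps of $U(2)$ and $U(6)$ are the coefficients of the quadratic polynomials $\mathbf{ba}$ and $\mathbf{ab}$. The hyperk\"ahler manifold $T^*\Gr(2,6)$ is
\[
M=\{\mathbf{ba}=\tau\cdot1\}/U(2).
\]
Let $K\s U(6)$ be the torus of matrices $\diag(s_1,s_2,t_1,t_1,t_2,t_2)$. It fixes the point $p$ given by $a=\binom10$ and $b=0$. We choose its moment map $\mu$ to vanish at $p$.

\emph{Step 1: expansion of $\mu$.} Write $a=\binom{a_1}{z}$ and $b=(b_1\ \ w)$, with $a_1,b_1$ of size $2\times2$, and split $\mathbf a,\mathbf b$ accordingly. Near $p$, we fix the gauge by taking $a_1$ positive Hermitian. Put
\[
\boldsymbol\alpha\coloneqq\mathbf a_1-1,\qquad\boldsymbol\beta\coloneqq\mathbf b_1-\tau,\qquad\mathbf Q\coloneqq\mathbf{wz}=Q_0+Q_1\tau+Q_2\tau^2.
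\]
The equation of $M$ becomes $\boldsymbol\beta+\tau\boldsymbol\alpha+\boldsymbol{\beta\alpha}=-\mathbf Q$. By the implicit function theorem, $x=(z,w)$ is a system of real-analytic coordinates identifying $M$ near $p$ with $V=T_pM$ near $0$, and
\[
\boldsymbol\alpha=-\tfrac12Q_1-\tau Q_2+O(|x|^4),\qquad\boldsymbol\beta=-Q_0-\tfrac12\tau Q_1+O(|x|^4).
\]
Moreover, $\mathbf a_1\mathbf b_1-\tau=-\mathbf Q+[\boldsymbol\alpha,\boldsymbol\beta]$.

For $i,j\in\{1,2\}$, let $\mathbf z_{ij}$ be the $i$th half of the $j$th column of $\mathbf z$, and let $\mathbf w_{ij}$ be the $i$th half of the $j$th row of $\mathbf w$. Then $\mathbf Q_{jk}=\sum_i\mathbf w_{ij}\mathbf z_{ik}$. With $\phi_{ij}\coloneqq\mathbf w_{ij}\mathbf z_{ij}$, we find $\mu=\phi+\mu_4+O(|x|^6)$, where
\begin{align*}
\phi&=(-\phi_{11}-\phi_{21},\ -\phi_{12}-\phi_{22},\ \phi_{11}+\phi_{12},\ \phi_{21}+\phi_{22}),\\
\mu_4&=(\mathbf c_{11},\mathbf c_{22},0,0),\qquad\mathbf c\coloneqq[\tfrac12Q_1+\tau Q_2,\ Q_0+\tfrac12\tau Q_1].
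\end{align*}

\emph{Step 2: a necessary condition.} Suppose that a local $C^3$ diffeomorphism $f$ fixing $0$ maps $\phi^{-1}(0)$ into $\mu^{-1}(0)$. Its derivative at $0$ maps the algebraic set $\phi^{-1}(0)$ into itself. It maps it onto itself, since descending chains of algebraic sets stabilize. After composing with the inverse of this derivative, we may assume that
\[
f(x)=x+f_2(x)+f_3(x)+o(|x|^3),
\]
with $f_k$ homogeneous of degree $k$. Expanding $\mu(f(tx))=0$ in $t$ gives, for $x\in\phi^{-1}(0)$,
\begin{equation}\label{eq:orders}
d\phi_x(f_2)=0,\qquad\phi(f_2)+d\phi_x(f_3)+\mu_4(x)=0.
\end{equation}

Let $\Sigma\s\phi^{-1}(0)$ be the common zero set of the four maps $\phi_{ij}$. On the dense subset of $\Sigma$ where the four pairs $(\mathbf z_{ij},\mathbf w_{ij})$ are all nonzero, $\phi$ has its maximal rank $9$. At such points $\phi^{-1}(0)$ is a manifold, and $f_2$ is tangent to it. Differentiating the first equation of \eqref{eq:orders} along $f_2$ gives $2\phi(f_2)+d\phi_x(df_2(f_2))=0$. Hence the polynomial vector field $Y\coloneqq\frac12df_2(f_2)-f_3$ satisfies
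\begin{equation}\label{eq:obstruction}
\mu_4=d\phi(Y)\quad\text{on }\Sigma.
\end{equation}

\emph{Step 3: complexification.} The identity \eqref{eq:obstruction} persists on the Zariski closure of $\Sigma$ in $V\otimes_\R\C$. In this space, the $\mathbf z_{ij}$ and $\mathbf w_{ij}$ are independent $\C^2$-valued polynomials of degree at most one in $\tau$. The set $\Sigma$ is a product of four factors $\{\phi_{ij}=0\}$, and each factor contains the real points
\[
\mathbf z_{ij}=st\binom{\mathbf u_1}{\mathbf u_2},\quad\mathbf w_{ij}=st^{-1}(-\mathbf u_2,\mathbf u_1),\qquad\mathbf u_1=u_1+\tau\bar u_2,\quad\mathbf u_2=u_2-\tau\bar u_1,
\]
for $s\in\R$, $|t|=1$ and $u_1,u_2\in\C$. In the Zariski closure, $s$ and $t$ range over $\C^*$, and $\mathbf u_1,\mathbf u_2$ range over all polynomials of degree at most one. So the closure of each factor contains the subspaces $\{\mathbf z_{ij}=0\}$ and $\{\mathbf w_{ij}=0\}$.

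We may therefore evaluate \eqref{eq:obstruction} at the point
\[
\mathbf w_{11}=(1,0),\quad\mathbf z_{12}=\binom\tau0,\quad\mathbf w_{22}=(1-\tau,0),\quad\mathbf z_{21}=\binom{1+\tau}0,
\]
with the other four entries zero. There,
\[
\mathbf Q=\begin{pmatrix}0&\tau\\1-\tau^2&0\end{pmatrix},\qquad\mathbf c_{11}=\tfrac12(1+\tau^2).
\]
The polynomials $\delta_{ij}\coloneqq d\phi_{ij}(Y)$ have degree at most two. Moreover, $\delta_{11}$ has degree at most one, while $\delta_{12}$, $\delta_{22}$ and $\delta_{21}$ are divisible by $\tau$, $1-\tau$ and $1+\tau$ respectively. The last two components of \eqref{eq:obstruction} read $\delta_{11}+\delta_{12}=0$ and $\delta_{21}+\delta_{22}=0$. Hence $\delta_{11}\in\C\tau$ and $\delta_{21}\in\C(1-\tau^2)$. The first component now says that $1+\tau^2$ is a linear combination of $\tau$ and $1-\tau^2$. This contradiction proves part (ii).

\subsection{A non-normal component}

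We start from a well-known reducible quotient (cf.\ \cite{Ter}). Let $\mathrm{SL}_2(\C)$ act on $\C^2\otimes\C^4$, where the second factor carries a nondegenerate symmetric form. The moment map vanishes on the maps $\C^2\to\C^4$ with isotropic image, and the invariants are generated by the Pl\"ucker coordinates. The reduction is thus the cone $Y=Y_1\cup Y_2$ over the two families of isotropic planes in $\C^4$.

Now let $K=\mathrm{Spin}(5)$, whose complexification is $\Sp_4(\C)$, and let
\[
M=U\oplus U^*=(\R^5\otimes\H)\oplus(\C^4\otimes\C^4).
\]
In the last summand, $K$ acts on the first factor by the spin representation, and the second factor is orthogonal. This is the ADHM representation for $\mathrm{SO}(4)$-instantons of charge two. Take $p=e\otimes1$, with $e\in\R^5$ a unit vector. Then $\mu(p)=0$, the stabilizer is $L=\mathrm{SU}(2)\times\mathrm{SU}(2)$, and the slice is
\[
V=\H\oplus(\C^2_+\otimes\C^4)\oplus(\C^2_-\otimes\C^4),
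\]
where $\C^2_\pm$ are the half-spin representations. So $M\slll K$ is modelled near $q$ on $\C^2\times Y\times Y$, and it has the four local branches $\C^2\times Y_i\times Y_j$.

Choose $\gamma\in K$ with $\gamma e=-e$. It reverses the orientation of $e^\perp$, so it interchanges $\C^2_+$ and $\C^2_-$. The element $-\gamma$ of $K\times\{\pm1\}$ fixes $p$. This larger group has the same Lie algebra and the same orbit through $p$ as $K$. Carrying out the construction of \S\ref{sec:normal} for it gives a local model for $M\slll K$ which is also equivariant under $-\gamma$. In this model, $-\gamma$ interchanges the branches $\C^2\times Y_1\times Y_2$ and $\C^2\times Y_2\times Y_1$.

On the other hand, $-\gamma$ acts on $M\slll K$ as the scalar $-1$. This scalar lies in the connected group $\C^*$ of dilations, so it preserves every irreducible component. The two branches therefore belong to a single irreducible component. A normal variety is analytically irreducible at each point, so this component is not normal. This proves part (iii).\qed

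\end{document}
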